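\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{times,booktabs,mathtools,amssymb,amsthm,enumitem}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator*{\pr}{\mathbb{P}}

\title{Learning Intersections of Halfspaces from Adversarial Sequences:\\ Algorithms beyond Threshold Degree}
\author{Claude}
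\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Klivans, Stavropoulos, and Vasilyan showed how to learn intersections of halfspaces under distribution shift when the training data are Gaussian. With no assumption on the data, even two halfspaces are poorly understood. Two halfspaces of weight $W$ on $\{0,1\}^n$ can be learned in time $n^{O(\log W)}$, and Sherstov proved that sign-representing polynomials cannot lower this exponent. For arbitrary weights, Alman, Patel, and Servedio recently obtained time $2^{\tilde O(\sqrt n)}$ from i.i.d.\ examples.

We give a deterministic algorithm that learns any function of two halfspaces in time $n^{O(\sqrt{\log W\log n})}$, where only \emph{one} of the two needs to have weight at most $W$. It works in the mistake-bound model, so the examples may be chosen adversarially. This yields (1) the first subexponential-time online learner for the intersection of two arbitrary halfspaces, (2) faster distribution-free PAC learning for all weights between $n^{\omega(1)}$ and $2^{n/\log^{O(1)} n}$, and (3) a quasipolynomial-time learner when one halfspace is arbitrary and the other has polynomial weight. For $k$ halfspaces the exponent of $n$ is $\poly(k)(\log W)^{1-1/k}(\log n)^{1/k}$.

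The proof replaces a sign-representing polynomial by a short sequence of polynomials that may make errors of tiny magnitude. We learn such sequences with the ellipsoid method and construct them by truncating theta series.
\end{abstract}

\section{Introduction}

Intersections of halfspaces are a standard test case for theories of learning with distribution shift. In the model of testable learning with distribution shift (TDS learning) \cite{KSV24a}, the learner trains on one distribution and must either reject a second, unlabeled distribution or predict well on it. Klivans, Stavropoulos, and Vasilyan \cite{KSV24b} gave fast TDS learners for intersections of halfspaces with Gaussian training data. They treat the complexity of ordinary PAC learning as the best that one can hope for under shift.

Once the Gaussian assumption is dropped, that benchmark is itself a major open problem. Whether the intersection of \emph{two} halfspaces can be learned efficiently under an arbitrary distribution has been asked for over thirty years \cite{Bau90,BR92}. The classical approach writes the target as the sign of a low-degree polynomial and applies linear programming. The least possible degree is called the \emph{threshold degree}. For two halfspaces of weight $W$ it is $O(\log W)$, which gives time $n^{O(\log W)}$ \cite{KOS04}. Sherstov \cite{She13b} showed that this is the limit of the approach: some pair of halfspaces of weight $2^{O(n)}$ has an intersection of threshold degree $\Omega(n)$. The first subexponential algorithm appeared only in 2026 \cite{APS26}. It runs in time $2^{\tilde O(\sqrt n)}$, is randomized, and relies on examples drawn from one fixed distribution.

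We show that polynomials of degree far below the threshold degree suffice for learning. Our learner works in the mistake-bound model \cite{Lit88}, in which the source of examples may change arbitrarily at every step and the learner sees each label after predicting it.

\subsection{Our Results}

A halfspace $\sign(w\cdot x-w_0)$ on $\{0,1\}^n$ has \emph{weight} at most $W$ if the $w_i$ are integers with $\sum_{i=0}^n|w_i|\le W$. A \emph{function of $k$ halfspaces} is any $F(h_1,\dots,h_k)$, where the $h_i$ are halfspaces and $F:\{\pm1\}^k\to\{\pm1\}$ is arbitrary and unknown. Intersections are the case $F=\mathrm{AND}$.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $n,k\ge2$ and $W\ge n$. There is a deterministic algorithm that learns, in the mistake-bound model, every function of $k$ halfspaces on $\{0,1\}^n$ of which at least $k-1$ have weight at most $W$. Its number of mistakes and its time per example are at most
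\[
n^{O\left(k^{10}\,(\log W)^{1-1/k}\,(\log n)^{1/k}\right)}.
\]
The class is therefore also PAC learnable under every distribution, in this time multiplied by $\poly(1/\eps,\log(1/\delta))$.
\end{theorem}

Table~\ref{table:results} lists consequences. Every halfspace has weight $2^{O(n\log n)}$, so the theorem covers arbitrary weights. We know of no earlier $2^{o(n)}$-time online learner, even for $k=2$. For two halfspaces of weight $2^{n^c}$ with $0<c<1$, the best previous PAC running time was $2^{\tilde O(n^{\min\{c,1/2\}})}$, and ours is $2^{\tilde O(n^{c/2})}$. The running time for $k=2$ is also at most $2^{O(\log^3n)}\cdot W$, whereas the threshold degree approach gives $W^{\Theta(\log n)}$.

\begin{table}[ht]
\centering\small
\begin{tabular}{c l l l l}
\toprule
 & \textbf{Halfspaces} & \textbf{Model} & \textbf{Previous time} & \textbf{This work}\\
\midrule
1 & Two, arbitrary & Online & $2^{O(n)}$ & $2^{O(\sqrt n\log^2n)}$\\
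2 & $k=O(1)$, arbitrary & Online & $2^{O(n)}$ & $2^{O(n^{1-1/k}\log^2n)}$\\
3 & Two, of weight $W\ge n$ & Online, PAC & $n^{O(\log W)}$ \cite{KOS04} & $n^{O(\sqrt{\log W\log n})}$\\
4 & One arbitrary, $O(1)$ of weight $n^{O(1)}$ & Online, PAC & $2^{\tilde O(\sqrt n)}$ \cite{APS26} & $n^{O(\log n)}$\\
5 & Two, each on $s\ge\log n$ variables & Online, PAC & $n^{O(s)}$ & $n^{O(\sqrt{s\log s\log n})}$\\
\bottomrule
\end{tabular}
\caption{Distribution-free learning of functions of halfspaces on $\{0,1\}^n$ (Corollary~\ref{cor:cube}). The bound of \cite{APS26} is for PAC learning only, and in that model it also applies to the other rows. Our bounds in rows 3 and 5 need the restriction on just one of the two halfspaces.}
\label{table:results}
\end{table}

Because the exponent is sublinear in $\log W$, we can afford to assume a margin much smaller than the reciprocal of the sample size. This gives a smoothed result for real inputs (Corollary~\ref{cor:smoothed}). Take any distribution on $[-1,1]^n$ and any function of $k=O(1)$ halfspaces, and perturb the thresholds at random by at most $\sigma$. The resulting concept is learnable in time $2^{O(\log^{k+1}n)}\poly(1/\sigma,1/\eps)$.

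\paragraph{What We Do Not Prove.}
We do not obtain a polynomial or quasipolynomial algorithm for two arbitrary halfspaces. In the PAC model with unrestricted weights, we match the exponent $1/2$ of \cite{APS26} for $k=2$ without improving it, and their algorithm is faster for constant $k\ge3$. When all weights are polynomial we do not improve on \cite{KOS04}. Finally, an online learner receives labels from the shifted data, so our results are not TDS guarantees.

\subsection{Techniques}

\paragraph{Peelings.}
An $\eta$-\emph{peeling} of $f$ is a sequence of polynomials $P_1,\dots,P_R$. At each point $x$, some $P_j$ has the sign of $f(x)$ and magnitude at least $1$, and any earlier polynomial with the wrong sign has magnitude at most $\eta$. When $\eta=0$, the polynomials can be combined into one sign-representation, so nothing is gained. We show that when $\eta$ is inversely proportional to the number of monomials, the degree can drop polynomially while the sequence remains learnable.

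\paragraph{Learning a Peeling.}
The learner keeps one ellipsoid of candidates for each $P_j$. If every candidate for $P_j$ is small at $x$, the learner knows that $x$ belongs to a later level and moves on. Otherwise it predicts with the center of the ellipsoid. A mistake then gives a linear constraint that the true $P_j$ satisfies, and the ellipsoid shrinks. No level is ever restarted.

\paragraph{Constructing a Peeling.}
Let $a$ and $b$ be the affine forms of two halfspaces, and map each point to $(\ln|a|,\ln|b|)$. The monomial $a^ib^j$ is largest at the boundary of the convex hull of the image, in direction $(i,j)$. We combine monomials with Gaussian weights on their exponents. By Poisson summation, the resulting theta series has exactly the sign of $f$. We then truncate it to exponents close to a random ray. The truncation is accurate on a thin cap of the hull and negligible on the rest of it. We remove the points that it classifies and repeat.

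The following count explains the exponent. A sign-representation must handle a square of area $\log^2W$ in the logarithmic plane. A polynomial of degree $D$ has about $D^2$ monomials in $a$ and $b$, which leads to $D\approx\log W$. One step of a peeling sees only a band along the boundary, of length $\log W$ and thickness $\log(1/\eta)/D\approx\log n$. This leads to $D^2\approx\log W\log n$.

\subsection{Related Work}

\paragraph{Intersections of Halfspaces.}
The threshold degree upper bound of \cite{KOS04} builds on rational approximation of the sign function \cite{New64,BRS95}, and it was adapted to margins in \cite{KS08}. Lower bounds on threshold degree are due to Sherstov \cite{She13a,She13b}, and lower bounds on sign rank appear in \cite{BJ26}. The closest recent algorithm is that of \cite{APS26}. It PAC learns any function of $k$ halfspaces over $\R^n$ in time $2^{\sqrt n(\log n)^{O(k)}}$, using Forster transforms and random regions. Patel and Vempala \cite{PV26} PAC learn intersections of $k$ halfspaces of weight $W$ in time $2^{O(\sqrt{n\log(nW)\log k})}\poly(k,nW)$. Both exponents grow polynomially in $n$ however small the weights are. Faster algorithms are known under distributional assumptions \cite{DMRT25}. For many halfspaces with margin $\gamma$, there are algorithms with exponent $\poly(1/\gamma)$ \cite{CKKMS24,KW25}. Superpolynomial hardness of improper learning is known for a growing number of halfspaces \cite{KS09,DV21,Tie24}.

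\paragraph{Distribution Shift.}
The Gaussian results of \cite{KSV24b} were improved in \cite{CKKSV24}, and \cite{DIKM26} gives tight bounds for intersections in a related model. Without a distributional assumption, TDS learning a single halfspace to error $\eps$ is at least as hard as PAC learning an intersection of $\Omega(1/\eps)$ halfspaces \cite{KPSV26}. Distribution-free TDS learning therefore depends on the problem studied here.

\paragraph{Sources of Our Tools.}
Maass and Tur\'an \cite{MT94} used the ellipsoid method for online learning of one halfspace. Making a shallow cut only when the ellipsoid is wide in the current direction is an idea from contextual pricing \cite{CLP20}. The arrangement into levels follows the online algorithm for decision lists \cite{Blu98}. Repeatedly classifying the points on which a linear function is large goes back to outlier removal \cite{BFKV98,DV04}. The estimates for Gaussian sums over lattices are those behind the smoothing parameter \cite{Ban93,MR07}.

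\subsection{Preliminaries}

We set $\sign(0)=1$ and apply $\sign$ to vectors coordinatewise. For $z\in\R^k$ and $v\in\Z^k$, write $z^v=\prod_iz_i^{v_i}$. For a polynomial $P$, let $\|P\|_1$ be the sum of the absolute values of its coefficients. The norm $\|\cdot\|$ is Euclidean.

Throughout, $X$ is a finite set of rational points in $[-1,1]^n$, which the learner need not know. An affine function $a$ has \emph{range $W$ on $X$} if $\|a\|_1\le W$ and $|a(x)|\ge1$ for all $x\in X$. In that case $1\le|a(x)|\le W$ on $X$. A halfspace of weight $W$ on the cube equals $\sign(a)$ for $a(x)=2(w\cdot x-w_0)+1$, which has range $2W+1$. A halfspace on $s$ Boolean variables has a representation of weight $2^{O(s\log s)}$ \cite{MTT61}.

\paragraph{Learning Setup.}
In each round of the \textbf{mistake-bound model}, an adversary presents $x\in X$, the learner predicts $f(x)$, and the true label is revealed. Our learner changes its state only after a mistake. If such a learner makes at most $M$ mistakes, it can be turned into a PAC learner with error $\eps$ and failure probability $\delta$ that uses $O(\frac M\eps\log\frac M\delta)$ examples \cite{Ang88}: one feeds it random examples until some hypothesis survives a long enough run.

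An ellipsoid is a set $E(c,A)=\{p:(p-c)^\top A^{-1}(p-c)\le1\}$ with $A$ positive definite. On this set, $g\cdot p$ ranges over $g\cdot c\pm\sqrt{g^\top Ag}$.

\begin{fact}[Shallow-Cut Ellipsoid Method, {\cite[Section 3.3]{GLS88}}]\label{fact:ellipsoid}
Given $N\ge2$ and rationals $\Lambda\ge1$ and $\nu\in(0,1)$, there is a deterministic procedure that maintains a rational ellipsoid $E(c,A)\subseteq\R^N$, initially the ball of radius $\Lambda$ about the origin. Each update takes a nonzero rational vector $g$. Let $K$ be a closed convex subset of the initial ball, and suppose that at every update
\begin{equation}\label{eq:cut}
g\cdot p\le g\cdot c+\frac{\sqrt{g^\top Ag}}{N+1}\qquad\text{for all }p\in K.
\end{equation}
Then the ellipsoid always contains $K$, and its volume is at most $\nu$ after $\poly(N,\log\Lambda,\log(1/\nu))$ updates. Each update takes time polynomial in these quantities and in the bit length of $g$.
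\end{fact}

\section{Online Learners from Peelings}

\begin{definition}[Peeling]\label{def:peeling}
Let $f:X\to\{\pm1\}$ and $\eta\ge0$. A sequence of polynomials $P_1,\dots,P_R$ is an \emph{$\eta$-peeling} of $f$ if for every $x\in X$ there is an index $j$ such that
\[
f(x)P_j(x)\ge1\qquad\text{and}\qquad f(x)P_i(x)\ge-\eta\ \text{ for all }i<j.
\]
Its \emph{length} is $R$, its \emph{degree} is $\max_j\deg P_j$, and its \emph{norm} is $\max_j\|P_j\|_1$.
\end{definition}

Fix a degree $D\ge1$ and let $N=\binom{n+D}{D}$. Let $\phi(x)\in[-1,1]^N$ be the vector of all monomials in $x$ of degree at most $D$.

\begin{theorem}[Learning Peelings]\label{thm:learn}
Let $\eta=\frac1{4(N+1)}$. Suppose that $f$ has an $\eta$-peeling of degree at most $D$, length at most $R$ and norm at most $\Gamma$, where $\Gamma\ge2$ is an integer. Then Algorithm~\ref{alg:main} makes at most $R\cdot\poly(N,\log\Gamma)$ mistakes on any sequence of examples. Its time per round is $R\cdot\poly(N,\log\Gamma,b)$, where $b$ bounds the bit length of an example.
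\end{theorem}

\begin{algorithm}[ht]
\caption{Online Learner for Peelings}\label{alg:main}
\KwIn{Degree $D$, length $R$, norm bound $\Gamma$}
For each $j\in[R]$, start a copy $E(c_j,A_j)$ of the procedure of Fact~\ref{fact:ellipsoid}, with $\Lambda=\Gamma+1$ and $\nu=\frac12(\eta/N^2)^N$.\\
\For{each example $x$}{
For each $j$, let $\mu_j=c_j\cdot\phi(x)$ and $r_j^2=\phi(x)^\top A_j\phi(x)$.\\
Call level $j$ \emph{active} if $|\mu_j|\ge1/2$ or $r_j^2\ge1/4$.\\
\textbf{Predict} $\sign(\mu_j)$ for the first active level $j$, or $1$ if no level is active.\\
Receive the label $y$. If level $j$ predicted wrongly, \textbf{update} copy $j$ with $g=-y\,\phi(x)$.
}
\end{algorithm}

\begin{proof}
Pad the peeling with zero polynomials so that it has length $R$. Let $K_j$ be the ball of radius $\eta/N$ about the coefficient vector of $P_j$. It lies in the initial ball and has volume greater than $\nu$. Since $\|\phi(x)\|\le N$, we have
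\begin{equation}\label{eq:ball}
|p\cdot\phi(x)-P_j(x)|\le\eta\qquad\text{for all }p\in K_j\text{ and }x\in X.
\end{equation}
We show by induction over the rounds that every update to copy $j$ satisfies \eqref{eq:cut} for $K=K_j$. In particular, $K_j\subseteq E(c_j,A_j)$ at all times.

Consider an example $x$ with label $y=f(x)$. If level $i$ is not active, then $|P_i(x)|\le|\mu_i|+r_i<1$. Hence the index $j^*$ given by Definition~\ref{def:peeling} is active. The first active level $j$ therefore exists and satisfies $j\le j^*$, so $yP_j(x)\ge-\eta$.

Suppose that the prediction is wrong. Then $g\cdot c_j=-y\mu_j=|\mu_j|$, and $g\ne0$ because $\phi$ includes the constant monomial. By \eqref{eq:ball}, every $p\in K_j$ satisfies
\[
g\cdot p\le2\eta=\frac1{2(N+1)}\le|\mu_j|+\frac{r_j}{N+1},
\]
where the last step uses that level $j$ is active. This is \eqref{eq:cut}.

Each ellipsoid thus keeps a volume greater than $\nu$. By Fact~\ref{fact:ellipsoid}, it is updated at most $\poly(N,\log\Gamma)$ times. Every mistake causes one update, which proves the mistake bound. The time bound follows from Fact~\ref{fact:ellipsoid} as well.
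\end{proof}

\section{Low-Degree Peelings for Functions of Halfspaces}

Fix $k\ge2$ and $F:\{\pm1\}^k\to\{\pm1\}$, and let $C_0=3072$. The goal of this section is the following structural result.

\begin{theorem}[Peelings for Functions of Halfspaces]\label{thm:peel}
Let $L\ge1$, $U\ge e^L$ and $H\ge3k$. Let $f=F(\sign a_1,\dots,\sign a_k)$, where $a_1$ has range $U$ on $X$ and $a_2,\dots,a_k$ have range $e^L$ on $X$. Let $D$ be an integer with
\begin{equation}\label{eq:degree}
D\ge C_0k^5\max\left\{\sqrt H,\ (L^{k-1}H)^{1/(k+1)}\right\}.
\end{equation}
Then $f$ has an $e^{-H}$-peeling of degree at most $D$, length at most $(1+D\ln U)(1+DL)^{k-1}$ and norm at most $2^{k+4}U^D$.
\end{theorem}

The degree does not depend on $U$. We build the peeling from polynomials in the $k$ variables $z_i=a_i(x)$.

\subsection{Warm-up: An Infinite Series with the Correct Sign}

For $v\in\Z^k$ and a positive definite $k\times k$ matrix $\Sigma$, define
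\[
c_v=\sum_{\tau\in\{\pm1\}^k}F(\tau)\,\tau^v,\qquad\qquad\mathcal E(\Sigma)=\sum_{u\in\Z^k\setminus\{0\}}e^{-\pi^2u^\top\Sigma u/2}.
\]
Note that $|c_v|\le2^k$.

\begin{lemma}[Theta Series]\label{lem:theta}
Let $G$ be the density of $\mathcal N(v_0,\Sigma)$ on $\R^k$. Let $z\in(\R\setminus\{0\})^k$, let $\xi_i=\ln|z_i|$, and put
\[
\Theta(z)=\sum_{v\in\Z^k}c_v\,G(v)\,z^v,\qquad\qquad B=\exp\left(v_0\cdot\xi+\tfrac12\xi^\top\Sigma\xi\right).
\]
Then $|\Theta(z)-F(\sign z)\,B|\le\mathcal E(\Sigma)\,B$. Moreover, $\sum_{v\in\Z^k}G(v)\le1+\mathcal E(\Sigma)$.
\end{lemma}

\begin{proof}
Let $\chi=\sign z$, so that $z^v=\chi^ve^{v\cdot\xi}$. Completing the square gives $G(v)e^{v\cdot\xi}=B\,\tilde G(v)$, where $\tilde G$ is the density of $\mathcal N(\tilde v,\Sigma)$ with $\tilde v=v_0+\Sigma\xi$. Substituting $\tau=(-1)^\alpha\chi$, with coordinatewise operations, we get
\[
c_v\chi^v=\sum_{\alpha\in\{0,1\}^k}F\big((-1)^\alpha\chi\big)\,e^{\mathrm i\pi\alpha\cdot v}.
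\]
For each $\alpha$, the Poisson summation formula gives
\begin{equation}\label{eq:poisson}
\sum_{v\in\Z^k}\tilde G(v)\,e^{\mathrm i\pi\alpha\cdot v}=\sum_{u\in\alpha+2\Z^k}e^{\mathrm i\pi u\cdot\tilde v}\,e^{-\pi^2u^\top\Sigma u/2}.
\end{equation}
Summing over $\alpha$, we obtain
\[
\Theta(z)=B\sum_{u\in\Z^k}F\big((-1)^u\chi\big)\,e^{\mathrm i\pi u\cdot\tilde v}\,e^{-\pi^2u^\top\Sigma u/2}.
\]
The term $u=0$ contributes $F(\chi)B$, and the other terms contribute at most $\mathcal E(\Sigma)B$ in absolute value. The second claim follows from \eqref{eq:poisson} with $\alpha=0$ and $\xi=0$.
\end{proof}

If $\mathcal E(\Sigma)\le1/2$, then $\Theta$ has the correct sign everywhere. It remains to choose $\Sigma$ so that few terms of the series matter.

\subsection{Choosing a Direction}

Let $m=k-1$. We use Gaussians that are long in a direction $(1,\theta)$ and short in the other directions. For $\theta\in\R^m$ and $s_1,s_2>0$, let $\Sigma_\theta$ be the covariance matrix of $(t,\,t\theta+\omega)$, where $t\sim\mathcal N(0,s_1^2)$ and $\omega\sim\mathcal N(0,s_2^2I_m)$ are independent. For $u=(u_1,u')\in\R\times\R^m$ we have
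\[
u^\top\Sigma_\theta u=s_1^2(u_1+\theta\cdot u')^2+s_2^2\|u'\|^2.
\]
A random direction has two useful properties. The Gaussian is spread out with respect to the integer lattice, and the caps of a given point set in that direction are narrow.

\begin{lemma}[Good Direction]\label{lem:direction}
Let $Y\subseteq\R\times[0,L]^m$ be finite and nonempty, let $\rho\in(0,1]$, and suppose that $s_1\ge8(1+1/s_2)^m$. Then there are $\theta\in[1,2]^m$ and $\zeta^0\in Y$ with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\mathcal E(\Sigma_\theta)\le1/2$.
\item For any $\zeta\in Y$, write $\zeta-\zeta^0=(\xi_1,q)\in\R\times\R^m$ and $p=\xi_1+\theta\cdot q$. Then
\[
p\le0\qquad\text{and}\qquad\rho\,\|q\|\le\sqrt m\,|p|+4mL\rho^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\theta$ uniformly from $[1,2]^m$. We show that each property holds with probability at least $3/4$.

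\paragraph{Property (a).}
For $s>0$ let $I(s)=\int_\R e^{-\pi^2s^2y^2/2}\,dy$, so that $I(s)\le1/s$. Comparing a sum with an integral gives $\sum_{j\in\Z\setminus\{0\}}e^{-\pi^2s^2j^2/2}\le I(s)$. Hence the terms of $\mathcal E(\Sigma_\theta)$ with $u'=0$ contribute at most $1/s_1$. For an integer vector $u'\ne0$, the number $\theta\cdot u'$ is uniform modulo $1$, and so
\[
\E_\theta\sum_{u_1\in\Z}e^{-\pi^2s_1^2(u_1+\theta\cdot u')^2/2}=I(s_1)\le\frac1{s_1}.
\]
Together these bounds give
\[
\E_\theta\,\mathcal E(\Sigma_\theta)\le\frac1{s_1}\sum_{u'\in\Z^m}e^{-\pi^2s_2^2\|u'\|^2/2}\le\frac{(1+1/s_2)^m}{s_1}\le\frac18.
\]
Markov's inequality now gives (a) with probability at least $3/4$.

\paragraph{Property (b).}
For $\vartheta\in\R^m$ let $h(\vartheta)=\max_{\zeta\in Y}(1,\vartheta)\cdot\zeta$, and define
\[
\Delta_i=h(\theta+\rho e_i)+h(\theta-\rho e_i)-2h(\theta).
\]
Since $h$ is convex, $\Delta_i\ge0$. Fix all coordinates of $\theta$ except the $i$-th, and regard $d(\theta_i)=h(\theta+\rho e_i)-h(\theta)$ as a function of that coordinate. It takes values in $[0,\rho L]$, because the last $m$ coordinates of every point of $Y$ lie in $[0,L]$. Therefore
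\[
\int_1^2\Delta_i\,d\theta_i=\int_1^2\big(d(y)-d(y-\rho)\big)\,dy=\int_{2-\rho}^2d(y)\,dy-\int_{1-\rho}^1d(y)\,dy\le L\rho^2.
\]
By Markov's inequality, $\sum_i\Delta_i\le4mL\rho^2$ with probability at least $3/4$. Assume that this holds.

Let $\zeta^0$ attain the maximum defining $h(\theta)$. Then $p\le0$ for every $\zeta\in Y$. The two numbers
\[
\Delta_i^\pm=h(\theta\pm\rho e_i)-(1,\theta\pm\rho e_i)\cdot\zeta^0
\]
are nonnegative and add up to $\Delta_i$. For $\zeta\in Y$ we have
\[
p\pm\rho q_i=(1,\theta\pm\rho e_i)\cdot(\zeta-\zeta^0)\le\Delta_i^\pm\le\Delta_i.
\]
Thus $\rho|q_i|\le|p|+\Delta_i$ for each $i$. The triangle inequality gives $\rho\|q\|\le\sqrt m\,|p|+\sum_i\Delta_i$, which proves (b).
\end{proof}

\subsection{Truncating the Series}

The next proposition provides one step of the peeling.

\begin{proposition}[One Step]\label{prop:step}
Let $L\ge1$ and $H\ge3k$, and let $D$ satisfy \eqref{eq:degree}. Let $Z\subseteq\R^k$ be a finite nonempty set whose points satisfy $|z_1|\ge1$ and $1\le|z_i|\le e^L$ for $i\ge2$. Then there are a point $z^0\in Z$ and a polynomial $Q$, with $\deg Q\le D$ and $\|Q\|_1\le2^{k+4}$, such that the following hold.
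\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $F(\sign z)\,Q(z)\ge-e^{-H}$ for all $z\in Z$.
\item $F(\sign z)\,Q(z)\ge1$ for all $z\in Z$ with $\max_i\big|\ln|z_i|-\ln|z_i^0|\big|\le1/D$.
\end{enumerate}
\end{proposition}

\begin{proof}
We fix the parameters, define $Q$, and then treat points far from the cap and points in the cap separately.

\paragraph{Parameters.}
Set
\[
\lambda=\max\left\{1+\frac1m,\ \Big(\frac{8k^2L}{\sqrt H}\Big)^{\frac1{k+1}}\right\},\quad
s_1=8k^2\lambda^m,\quad s_2=\frac1{\lambda-1},\quad T=16\sqrt H\,s_1,\quad\rho=\frac{2\sqrt m\,s_2}{s_1}.
\]
Since $1+1/s_2=\lambda$, we have $s_1\ge8(1+1/s_2)^m$. Since $\lambda\ge k/(k-1)$, we have $s_2\le k/\lambda$. It follows that $\rho\le1$ and that
\begin{equation}\label{eq:curvature}
\sqrt m\,TL\rho^2=\frac{64m^{3/2}\sqrt H\,L\,s_2^2}{s_1}\le\frac{8m^{3/2}\sqrt H\,L}{\lambda^{k+1}}\le H.
\end{equation}
Also, $\lambda^m\le\max\{e,\ 8k^2(L/\sqrt H)^{(k-1)/(k+1)}\}$. By \eqref{eq:degree},
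\begin{equation}\label{eq:T}
3kT=384k^3\sqrt H\,\lambda^m\le D.
\end{equation}

Apply Lemma~\ref{lem:direction} to $Y=\{(\ln|z_1|,\dots,\ln|z_k|):z\in Z\}$. This gives a direction $\theta$ and a point $\zeta^0$, which is the image of some $z^0\in Z$. Let $G$ be the density of $\mathcal N(T(1,\theta),\Sigma_\theta)$, and let $\Theta$ be the corresponding series from Lemma~\ref{lem:theta}. That lemma gives $\sum_vG(v)\le3/2$.

\paragraph{The Polynomial.}
Every $v\in\R^k$ can be written uniquely as $v=(t,\,t\theta+\omega)$. Define
\[
y(v)=\Big(\frac{t-T}{s_1},\ \frac\omega{s_2}\Big)\in\R^k,\qquad V=\{v\in\Z^k:\|y(v)\|\le8\sqrt H\}.
\]
The density $G(v)$ is proportional to $e^{-\|y(v)\|^2/2}$. Every $v\in V$ satisfies
\begin{equation}\label{eq:V}
\frac T2\le t\le\frac{3T}2\qquad\text{and}\qquad\|\omega\|\le8\sqrt H\,s_2=\frac{T\rho}{4\sqrt m}.
\end{equation}
Since $\theta\in[1,2]^m$ and $\rho\le1$, all coordinates of such a $v$ are positive. Their sum is at most $\frac32T(2k-1)+\frac T4$, which is at most $D$ by \eqref{eq:T}. Let $\bar z_i=z_i/|z_i^0|$ and define
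\[
Q(z)=8\sum_{v\in V}c_v\,G(v)\,\bar z^{\,v}.
\]
This is a polynomial in $z$ of degree at most $D$. As $|z_i^0|\ge1$, we have $\|Q\|_1\le8\cdot2^k\cdot\frac32\le2^{k+4}$.

Now fix $z\in Z$. Let $\xi=(\ln|\bar z_1|,\dots,\ln|\bar z_k|)=(\xi_1,q)$ and $p=\xi_1+\theta\cdot q$, so that $p\le0$. We have $|\bar z^{\,v}|=e^{v\cdot\xi}$ and $v\cdot\xi=tp+\omega\cdot q$. Multiplying the inequality of Lemma~\ref{lem:direction}(b) by $T/(4\sqrt m)$ and using \eqref{eq:curvature} gives
\begin{equation}\label{eq:cap}
8\sqrt H\,s_2\|q\|\le\frac{T|p|}4+H.
\end{equation}

\paragraph{Case I: $T|p|>12H$.}
Here every term of $Q$ is small. For $v\in V$, inequalities \eqref{eq:V} and \eqref{eq:cap} give
\[
v\cdot\xi\le-\frac{T|p|}2+\frac{T|p|}4+H\le-2H.
\]
Hence $|Q(z)|\le2^{k+4}e^{-2H}\le e^{-H}$, where we used $H\ge3k$.

\paragraph{Case II: $T|p|\le12H$.}
Here the terms outside $V$ are small. Let $w=(s_1p,\,s_2q)$, so that
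\[
v\cdot\xi=Tp+y(v)\cdot w\le y(v)\cdot w.
\]
The definition of $T$ gives $s_1|p|\le\frac34\sqrt H$, and \eqref{eq:cap} gives $s_2\|q\|\le\frac12\sqrt H$. Thus $\|w\|\le\sqrt H$. For $v\in\Z^k\setminus V$ we have $\|y(v)\|>8\sqrt H$, and therefore
\[
v\cdot\xi\le\frac{\|y(v)\|^2}8\le\frac{\|y(v)\|^2}4-8H.
\]
Let $G_2$ be the Gaussian density with the same mean as $G$ and covariance $2\Sigma_\theta$. Then $G(v)e^{\|y(v)\|^2/4}=2^{k/2}G_2(v)$. Since $\mathcal E(2\Sigma_\theta)\le\mathcal E(\Sigma_\theta)$, Lemma~\ref{lem:theta} gives $\sum_vG_2(v)\le3/2$. It follows that
\[
|Q(z)-8\Theta(\bar z)|\le8\cdot2^k\sum_{v\notin V}G(v)e^{v\cdot\xi}\le12\cdot2^{3k/2}e^{-8H}\le e^{-H}.
\]
The quantity $B$ of Lemma~\ref{lem:theta} is at least $e^{Tp}$, so $F(\sign z)\Theta(\bar z)\ge e^{Tp}/2$. We conclude that
\begin{equation}\label{eq:shallow}
F(\sign z)\,Q(z)\ge4e^{Tp}-e^{-H}.
\end{equation}

The two cases together prove (a). Under the hypothesis of (b), we have $T|p|\le T(2k-1)/D\le1$ by \eqref{eq:T}. We are then in Case II, and \eqref{eq:shallow} gives $F(\sign z)Q(z)\ge4/e-e^{-6}\ge1$.
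\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peel}]
Write $a(x)=(a_1(x),\dots,a_k(x))$. Partition $X$ into \emph{cells} according to the integer vector $(\lfloor D\ln|a_i(x)|\rfloor)_{i\in[k]}$. There are at most $(1+D\ln U)(1+DL)^{k-1}$ cells.

Let $X_1=X$. While $X_j$ is nonempty, apply Proposition~\ref{prop:step} to $Z=a(X_j)$ to obtain $z^0$ and $Q$, and set
\[
P_j(x)=Q(a(x)),\qquad X_{j+1}=\{x\in X_j:f(x)P_j(x)<1\}.
\]
Choose $x^0\in X_j$ with $a(x^0)=z^0$. By part (b) of the proposition, $X_{j+1}$ contains no point of the cell of $x^0$. Each step thus empties a cell, which bounds the length.

Given $x\in X$, let $j$ be the last index with $x\in X_j$. Then $f(x)P_j(x)\ge1$, and part (a) gives $f(x)P_i(x)\ge-e^{-H}$ for all $i<j$. So the sequence is an $e^{-H}$-peeling. Finally, $\deg P_j\le D$ and $\|P_j\|_1\le\|Q\|_1U^D\le2^{k+4}U^D$.
\end{proof}

\section{Learning Functions of Halfspaces}

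Theorem~\ref{thm:learn} requires $H$ to be of order $D\log n$. Solving \eqref{eq:degree} under this constraint gives our main bound, which we state for general domains.

\begin{theorem}[Online Learning of Functions of Halfspaces]\label{thm:general}
Let $n,k\ge2$ and $U\ge W\ge n+1$, and put
\[
D_0=k^{10}(\ln W)^{1-1/k}(\ln(n+1))^{1/k}.
\]
Let $f=F(\sign a_1,\dots,\sign a_k)$, where $a_1$ has range $U$ on $X$ and $a_2,\dots,a_k$ have range $W$ on $X$. With parameters depending only on $n,k,U,W$, Algorithm~\ref{alg:main} makes at most $n^{O(D_0)}\poly(\log U)$ mistakes. On examples of bit length $b$, its time per round is $n^{O(D_0)}\poly(\log U,b)$.
\end{theorem}

\begin{proof}
Let $L=\ln W$ and $\ell=\ln(n+1)$, so that $L\ge\ell\ge1$. Take $D=\lceil3C_0^2D_0\rceil$ and $H=3D\ell$. Then $H\ge3k$. Condition \eqref{eq:degree} is equivalent to the two inequalities
\[
D\ge3(C_0k^5)^2\,\ell\qquad\text{and}\qquad D^k\ge3(C_0k^5)^{k+1}L^{k-1}\ell.
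\]
Both follow from $D\ge3(C_0k^5)^2(L^{k-1}\ell)^{1/k}$. Theorem~\ref{thm:peel} therefore gives an $e^{-H}$-peeling of degree at most $D$. Since $N\le(n+1)^D$, we have
\[
e^{-H}=(n+1)^{-3D}\le\frac1{4(N+1)},
\]
so Theorem~\ref{thm:learn} applies. As $L\le D^2$ and $k^{10}\le D$, the length of the peeling is at most $(2D^3)^k\ln U=2^{O(D)}\ln U$. The logarithm of its norm is $O(D\log U)$. Substituting these bounds into Theorem~\ref{thm:learn} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $X=\{0,1\}^n$. The $k-1$ restricted halfspaces are given by forms of range $2W+1$, and the remaining one is given by a form of range $2^{O(n\log n)}$. Apply Theorem~\ref{thm:general} with $U$ the larger of these two numbers. The factor $\poly(\log U)$ is absorbed into $n^{O(D_0)}$. The PAC statement follows from the conversion described in the Preliminaries.
\end{proof}

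\begin{corollary}\label{cor:cube}
The bounds in the last column of Table~\ref{table:results} hold in the mistake-bound model, and hence in the distribution-free PAC model.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\log W=O(n\log n)$ for rows 1 and 2, with $k=2$ for row 3, with $\log W=O(\log n)$ for row 4, and with $k=2$ and $\log W=O(s\log s)$ for row 5.
\end{proof}

We end with the result for real inputs. Its proof is in Appendix~\ref{app:smoothed}.

\begin{corollary}[Smoothed Thresholds]\label{cor:smoothed}
Let $\D$ be any distribution on $[-1,1]^n$, let $a_1,\dots,a_k$ be affine with $\|a_i\|_1\le1$, and let $\sigma,\eps,\delta\in(0,1)$. Draw $\tau_1,\dots,\tau_k$ uniformly from $[-\sigma,\sigma]$, and let $f=F(\sign(a_1+\tau_1),\dots,\sign(a_k+\tau_k))$. There is an algorithm that runs in time
\[
\exp\left(k^{O(k)}\log^{k+1}n\right)\cdot\poly\left(\tfrac1\sigma,\tfrac1\eps,\tfrac1\delta\right)
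\]
and, with probability at least $1-\delta$ over the $\tau_i$ and the examples, outputs $h$ with $\pr_{x\sim\D}[h(x)\ne f(x)]\le\eps$. The same holds with all $\tau_i=0$ if $\pr_{x\sim\D}[|a_i(x)|\le\gamma]\le\gamma/\sigma$ for all $i$ and all $\gamma>0$.
\end{corollary}

\appendix

\section{Learning with Smoothed Thresholds}\label{app:smoothed}

\begin{proof}[Proof of Corollary~\ref{cor:smoothed}]
Let $\ell=\ln(n+1)$, let $L\ge\ell$ be a parameter, and put $\gamma=4e^{-L}$. Call $x$ \emph{bad} if $|a_i(x)+\tau_i|\le\gamma$ for some $i$, and let $\beta$ be the probability of a bad point under $\D$. For each fixed $x$, the probability over the $\tau_i$ that $x$ is bad is at most $k\gamma/\sigma$. By Markov's inequality,
\begin{equation}\label{eq:bad}
\beta\le\frac{3k\gamma}{\sigma\delta}
\end{equation}
with probability at least $1-\delta/3$. Under the alternative hypothesis of the corollary, \eqref{eq:bad} holds by a union bound. Assume \eqref{eq:bad} from now on.

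Round each coordinate of each example to a fixed rational grid in $[-1,1]$, changing it by at most $\gamma/2$. This changes each $a_i$ by at most $\gamma/2$, so points that are not bad keep their labels. Let $X$ be the finite set of roundings of such points. On $X$, each form $2(a_i+\tau_i)/\gamma$ has range $4/\gamma=e^L$.

Apply Theorem~\ref{thm:general} with $U=W=e^L$, and convert the result into a PAC learner with error $\eps/2$ and failure probability $\delta/3$. For an absolute constant $C\ge1$, this learner uses at most
\[
M=\frac1{\eps\delta}\exp\left(Ck^{10}L^{1-1/k}\ell^{\,1+1/k}\right)
\]
examples and runs in time $\poly(M)$. Now choose
\[
L=(2Ck^{10})^k\,\ell^{\,k+1}+2\ln\frac{36k}{\sigma\eps\delta^3}.
\]
The first term ensures that $M\le e^{L/2}/(\eps\delta)$. With \eqref{eq:bad}, the second term then gives
\[
M\beta\le\frac{12k\,e^{-L/2}}{\sigma\eps\delta^2}\le\frac\delta3.
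\]
So with probability at least $1-\delta/3$, no example is bad. In that event the examples are distributed according to $\D$ conditioned on not being bad. Except with probability $\delta/3$, the output, composed with the r	ounding, then has error at most $\eps/2$ under this conditional distribution. Since $M\ge1/\eps$, we have $\beta\le\eps/3$, and the error under $\D$ is at most $\eps$. The total failure probability is at most $\delta$. The running time is $\poly(M)=e^{O(L)}$, which is the claimed bound.
\end{proof}

\end{document}
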